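# Overcoming the curse of dimensionality for fully nonlinear parabolic integro-PDEs, with a sharp regularity threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct Monte Carlo algorithms that evaluate regular solutions of fully nonlinear parabolic integro-PDEs to accuracy $\varepsilon$ in dimension $d$ at cost polynomial in $d$ and $1/\varepsilon$. The equation may be degenerate and nonconvex, the jumps may have infinite activity, and the time horizon is arbitrary. Suppose the nonlinearity is $C^{1,1}$ for the maximum norm and the solution is bounded in $C^s$, uniformly in $d$. If $s>4$, the cost is $d^{O(1)}\varepsilon^{-p}$ for every $p>2s/(s-4)$. If $s<4$, every randomized algorithm needs exponentially many evaluations of the data. Under more smoothness we also obtain polynomial cost for the Euclidean norm. For smooth semilinear heat equations, and their small nonlinear perturbations in the Hessian, we prove the required regularity from assumptions on the data alone.

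## 1. Introduction

Deep BSDE methods, such as the scheme of Jakobsen and Mazid [1] for nonlinear integro-PDEs, are meant to overcome the curse of dimensionality. The estimate in [1] bounds the error by discretization errors and best-approximation errors of neural networks. It does not bound the cost. The underlying question is which nonlinear parabolic equations can be solved, by any method, at cost polynomial in $d$ and $1/\varepsilon$.

**Known results.** The existing general answers concern semilinear equations.

- Multilevel Picard methods have polynomial cost for nonlinearities $f(t,x,u)$ [2], and for $f(t,x,u,Du)$ Lipschitz in the *maximum* norm [3].
- For integro-PDEs with nonlinearity $f(t,x,u)$ there are analogous algorithms [4] and bounds on network size [5].
- Branching methods treat polynomial nonlinearities under a smallness condition [6].
- For nonlinearities Lipschitz in the *Euclidean* norm of $Du$, the usual case in control, Hutzenthaler and Nguyen [7] showed that multilevel Picard approximations suffer from the curse of dimensionality.

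Control of the volatility makes the equation nonlinear in its highest derivatives. For such equations there are convergent probabilistic schemes [8], branching representations under integrability conditions [9], and deep learning methods [10, 11, 12]. To my knowledge, no polynomial cost bound was known for a general class of fully nonlinear equations on an arbitrary time interval. The polynomial bounds for discrete-time Bellman equations [13, 14] are for a fixed discount factor and do not survive the continuous-time limit.

**What is new.** We prove:

1. a polynomial upper bound for fully nonlinear local and nonlocal equations, with an exponent that tends to the Monte Carlo exponent $2$ as the regularity grows (Theorem 1);
2. an exponential lower bound showing that its regularity threshold is sharp (Theorem 2);
3. a polynomial upper bound for the Euclidean norm (Theorem 3);
4. a dimension-free regularity theorem, which makes the upper bounds unconditional for a class of equations (Theorem 4).

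**The idea.** If $u\in C^s$, values of $u$ with error $\varepsilon$ determine its second derivatives with error $\varepsilon^{1-2/s}$. Linearizing a $C^{1,\alpha}$ nonlinearity at these approximate derivatives leaves a residual of size $\varepsilon^{(1+\alpha)(1-2/s)}$. The linearized equation can be solved by simulation. The resulting iteration is superlinear when $s>2+2/\alpha$. It then needs only $O(\log\log(1/\varepsilon))$ levels of nested simulation, and the product of their costs is polynomial.

Newton's method for parabolic equations is classical; see [15] for recent results. Using it to absorb a loss of derivatives is Moser's idea [16]. Recursive linearization of a smooth Bellman operator appears in discrete time in [13]. We also use Gaussian weights as in [8] and multilevel Monte Carlo [17].

## 2. Setting and results

The symbol $|\cdot|$ denotes the Euclidean norm, which for matrices and tensors is the Hilbert–Schmidt norm. All data are Borel measurable.

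### Regularity

Let $\xi\sim N(0,I_d)$ and $P_\tau\varphi(x)=\mathbb E\varphi(x+\sqrt\tau\xi)$. Write $s/2=k+\vartheta$ with $k\in\mathbb N_0$ and $0<\vartheta\le1$. For $\varphi\in C_b^2$ with values in a Euclidean space, put

$$\|\varphi\|_{(s)}=\sup_x\big\|\tau\mapsto P_\tau\varphi(x)\big\|_{C^{k,\vartheta}[0,\infty)}.$$

For fixed $d$ and noninteger $s$, this is a classical equivalent norm on the Hölder space $C_b^s$. Since $\partial_\tau P_\tau=\frac12\Delta P_\tau$, the norm $\|\varphi\|_{(2n)}$ is equivalent, uniformly in $d$, to $\sum_{l\le n}\|\Delta^l\varphi\|_\infty$, with distributional derivatives. For example, let $\phi$ and $\psi$ be bounded with bounded derivatives of all orders. Then $\phi(e\cdot x)$ with $|e|\le1$ and $\phi(d^{-1}\sum_i\psi(x_i,x_{i+1}))$ have norms bounded uniformly in $d$.

Bessel's inequality for Hermite polynomials gives

$$|D^jP_\tau\varphi(x)|^2\le j!\,\tau^{-j}\operatorname{Var}\varphi(x+\sqrt\tau\xi)\qquad(j\ge1).\tag{1}$$

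For $q=n-l\ge1$ we have $\Delta^l\varphi=\int_0^\infty\frac{r^{q-1}e^{-r}}{(q-1)!}P_r(1-\frac12\Delta)^q\Delta^l\varphi\,dr$. Hence

$$\|D^j\Delta^l\varphi\|_\infty\le C_n\|\varphi\|_{(2n)}\qquad(j+2l<2n).\tag{2}$$

### Equations

An *operator* is an expression

$$L\varphi=c\varphi+b\cdot D\varphi+\lambda\Delta\varphi+\operatorname{tr}(SD^2\varphi)+\mathbb E[\rho\,I_z\varphi],$$

$$I_z\varphi(x)=\frac{\varphi(x+z)-\varphi(x)-1_{|z|\le1}\,z\cdot D\varphi(x)}{1\wedge|z|^2}.$$

Here $S$ is symmetric and $(z,\rho)$ is a random element of $(\mathbb R^d\setminus\{0\})\times\mathbb R$. Every Lévy generator has this form. The *size* of $L$ is

$$|L|=|c|+|b|+|\lambda|+|S|+\|\rho\|_{L^\infty}.$$

We call $L$ *elliptic* if $\lambda I+S\ge0$ and $\rho\ge0$.

Let $A_0$ be an operator, and let $A=(A_1,\dots,A_m)$ be operators that share a jump variable $z$. Their coefficients and jump laws may depend on $(t,x)$. We consider

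$$\partial_tu+A_0u+F(t,x,Au)=0\quad\text{on }[0,T]\times\mathbb R^d,\qquad u(T,\cdot)=g.\tag{3}$$

A solution satisfies the time-integrated form of (3) at every point. Let $\|\cdot\|$ be the maximum norm or the Euclidean norm on $\mathbb R^m$, with dual norm $\|\cdot\|_*$. Write $\nabla F$ for the gradient in the last argument. Fix $\alpha\in(0,1]$ and $K,\Lambda\ge1$.

- **(H1)** $|a\cdot A|\le K\|a\|_*$ for all $a\in\mathbb R^m$. The operator $A_0$ is elliptic, has no zero-order term, and satisfies $|A_0|\le\Lambda$.
- **(H2)** The operator $\nabla F(t,x,y)\cdot A$ is elliptic for all $t,x,y$. Moreover $|F(t,x,0)|\le K$, $\|\nabla F\|_*\le K$, and
$$\|\nabla F(t,x,y)-\nabla F(t,x,y')\|_*\le K\|y-y'\|^\alpha.$$
- **(H3)** Equation (3) has a solution with $\sup_t\|u(t,\cdot)\|_{(s)}\le K$.

The choice $Au=(u,Du,D^2u,\Delta u)$ satisfies (H1) for both norms. It gives the general degenerate parabolic second-order equation. The equation of [1] has the form (3) when its coefficients are bounded, and is elliptic when its driver is nondecreasing in the nonlocal argument.

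A *step* consists of $O((d+m)^3)$ real operations and one of the following:

- an evaluation of $g$, $F$, $\nabla F$ or the coefficients;
- a draw of the jump variables, or of a uniform, Gaussian or Poisson variable.

Constants $C$ depend only on $s,\alpha,p,K,T$. They never depend on $d,m,\Lambda,\varepsilon$. Set

$$s_*=2+2/\alpha,$$

so that $s_*=4$ when $F$ is $C^{1,1}$.

**Theorem 1 (upper bound).** *Assume (H1)–(H3) with $s>s_*$, and let $p>2s/(s-s_*)$. There is a randomized algorithm which, given $(t,x)$ and $\varepsilon\in(0,1)$, computes $u(t,x)$ with root-mean-square error at most $\varepsilon$. Its expected number of steps is at most*

$$\Lambda^4B^{C\log\log B}\,\varepsilon^{-p},$$

*where $B=\lceil\log^3(16m)\rceil$ for the maximum norm and $B=16m$ for the Euclidean norm.*

Suppose $m$ and $\Lambda$ are polynomial in $d$. The total cost is then $d^{O(1)}\varepsilon^{-p}$ for the maximum norm, and $d^{O(\log\log d)}\varepsilon^{-p}$ for the Euclidean norm.

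**Theorem 2 (the threshold is sharp).** *Let $0<s<s_*$. There are $c,C>0$ such that for all large $d$ there exist an equation*

$$\partial_tu+F\big(t,\partial_{j(t)}^2u\big)=0,$$

*with $F$ convex and increasing in its second argument, and a family of terminal conditions, with the following properties.*

1. *(H1)–(H3) hold with $K=T=\Lambda=m=1$ for each terminal condition.*
2. *Any adaptive randomized algorithm that computes $u(0,0)$ with root-mean-square error at most $d^{-C}$ on the family evaluates $g$ at least $e^{cd}$ times in expectation on some member.*

*This remains true if each evaluation returns all derivatives of $g$.*

Since $s_*\to\infty$ as $\alpha\to0$, no finite regularity of $u$ removes the curse over the class of merely Lipschitz $F$.

**Theorem 3 (Euclidean norm).** *Assume (H1)–(H3) for the Euclidean norm, with $s=36$ and $A_0=0$. Let $A=(1,D,D^2,A')$, where $A'$ consists of at most $K$ operators independent of $x$. Let $F(t,x,y)=f(t,\zeta(t,x),y)$, where*

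- *$\zeta(t,\cdot)\in C^4(\mathbb R^d;\mathbb R^{d'})$ and $|D^j\zeta|\le K$ for $1\le j\le4$;*
- *$f(t,\cdot,\cdot)$ is $C^6$, and its derivatives of orders $1,\dots,6$ have norm at most $K$ as multilinear forms.*

*Then $u(t,x)$ can be computed with root-mean-square error $\varepsilon$ in at most $C\varepsilon^{-48}$ expected steps. Here a step may also evaluate derivatives of $g$ and $\zeta$ up to order $4$ and of $f$ up to order $6$, and may use $(d+d')^{O(1)}$ operations.*

The numbers 36 and 48 are not optimized.

**Theorem 4 (assumptions on the data only).** *Let $n\ge3$ and $T>0$, and consider*

$$\partial_tu+\tfrac12\Delta u+f(\zeta(x),u,Du,D^2u)=0,\qquad u(T,\cdot)=g.$$

*Suppose that $\|g\|_{(2n+4)}$, $\|\zeta\|_{(2n+4)}$ and $|f(0)|$ are at most $K$. Suppose that $f$ is $C^{2n+1}$, with derivatives of orders $1,\dots,2n+1$ bounded by $K$ as multilinear forms for the Euclidean norm. Suppose finally that the gradient of $f$ in its matrix argument has norm at most $1/64$. Then there is a solution with*

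$$\sup_t\|u(t,\cdot)\|_{(2n)}\le C(n,K,T).$$

*In particular, for $n=18$ this solution can be computed at polynomial cost by Theorem 3.*

For semilinear equations the smallness condition is vacuous. Thus, for smooth data, the obstruction found in [7] belongs to the multilevel Picard method and not to the problem.

**Scope.** Outside Theorem 4, (H3) is a hypothesis on the solution. Theorem 2 shows that it cannot be dropped. The endpoint $s=s_*$ is left open. The constants may be very large, and we make no claim about the training of neural networks.

## 3. Simulating linear equations

In this section $s\ge4$ and $\beta=s/2-1\ge1$. In Lemmas 5 and 6 the coefficients are frozen, so the operators commute with translations.

**Lemma 5 (probe).** *Let $0<\tau\le1$. In $C$ steps one can sample $(Z,w_L)\in\mathbb R^d\times\mathbb R$ such that $\hat L\varphi(x):=\mathbb E[w_L\varphi(x+Z)]$ satisfies*

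$$\|w_L\|_{L^q}\le Cq|L|/\tau\quad(q\ge2),\qquad\|\hat L\varphi-L\varphi\|_\infty\le C|L|\tau^\beta\|\varphi\|_{(s)}.$$

*The weight $w_L$ is linear in $(c,b,\lambda,S,\rho)$. The displacement $Z$ depends only on $z$ and auxiliary randomness.*

*Proof.* A finite sum of expressions $\mathbb E[w\varphi(x+Z)]$ is again of this form: choose a summand uniformly and multiply its weight by the number of summands.

Write $L=\lambda\Delta+L'$. By Gaussian integration by parts, the local part of $L'P_\tau\varphi(x)$ equals

$$\mathbb E\Big[\Big(c+\frac{b\cdot\xi}{\sqrt\tau}+\frac{\xi^TS\xi-\operatorname{tr}S}{\tau}\Big)\varphi(x+\sqrt\tau\xi)\Big].$$

For $|z|\le1$ and $r$ uniform on $[0,1]$, Taylor's formula gives

$$I_zP_\tau\varphi(x)=\mathbb E\Big[(1-r)\frac{(\xi\cdot z/|z|)^2-1}{\tau}\,\varphi(x+rz+\sqrt\tau\xi)\Big].$$

For $|z|>1$, it is a difference of two values of $P_\tau\varphi$. By Gaussian hypercontractivity, $L'P_\tau$ therefore has an exact representation with weight of $L^q$ norm at most $Cq|L|/\tau$, for $\tau\le k+1$.

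Let $\Pi_\tau=I-(I-P_\tau)^{k+1}$, a linear combination of $P_\tau,\dots,P_{(k+1)\tau}$. Then

$$\|L'\Pi_\tau\varphi\|_\infty\le C|L|\tau^{-1}\|\varphi\|_\infty,\qquad\|(I-\Pi_\tau)\varphi\|_\infty\le C\tau^{s/2}\|\varphi\|_{(s)}.\tag{4}$$

The second bound holds because $(I-\Pi_\tau)\varphi(x)$ is a finite difference of order $k+1$ of $r\mapsto P_r\varphi(x)$. The identity

$$\Pi_{\tau/2}-\Pi_\tau=\Pi_{\tau/2}(I-\Pi_\tau)-\Pi_\tau(I-\Pi_{\tau/2})$$

and (4) give $\|L'(\Pi_{\tau/2}-\Pi_\tau)\varphi\|_\infty\le C|L|\tau^\beta\|\varphi\|_{(s)}$. Also $L'\Pi_r\varphi=\Pi_rL'\varphi\to L'\varphi$ pointwise as $r\to0$. Summing over dyadic scales gives the same bound for $L'\varphi-L'\Pi_\tau\varphi$.

Finally choose $c_0,\dots,c_k$ such that $\sum_lc_l\pi(l)=2\pi'(0)$ for all polynomials $\pi$ of degree at most $k$. Taylor's formula gives

$$\Big\|\tau^{-1}\sum_lc_lP_{l\tau}\varphi-\Delta\varphi\Big\|_\infty\le C\tau^\beta\|\varphi\|_{(s)}.$$

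Take $\hat L=L'\Pi_\tau+\lambda\tau^{-1}\sum_lc_lP_{l\tau}$. ∎

By linearity we obtain a vector weight $w\in\mathbb R^m$ with $w_{a\cdot A}=a\cdot w$. Put $\hat A\varphi(x)=\mathbb E[w\varphi(x+Z)]$. By (H1) and duality,

$$\|\hat A\varphi(x)\|\le C\tau^{-1}\|\varphi\|_\infty,\qquad\|\hat A\varphi(x)-A\varphi(x)\|\le C\tau^\beta\|\varphi\|_{(s)}.\tag{5}$$

Taking $\tau=1$ shows that $\|Au\|\le C$.

In the Euclidean case, (5) also holds for vector-valued $\varphi$, with the Hilbert–Schmidt norm on the left. Indeed, if $\mathbb E(a\cdot w)^2\le N^2|a|^2$ for all $a$, then $|\mathbb E[w\otimes Y]|\le N\|Y\|_{L^2}$, as one sees by summing over the coordinates of $Y$. This gives the first bound in (4) for that norm, and the rest of the proof is unchanged.

**Lemma 6 (a stable step of high order).** *Let $N\ge1$, and let $L$ be elliptic with $|c|\le K^2$ and $|L|\le K^2N$. Let $0<\tau\le\frac12$ and $h=\tau^2/N^4$. In $C$ expected steps one can sample $(Z,W)$ such that*

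$$\mathbb EW^2\le1+Ch,\qquad\big|\mathbb E[W\varphi(x+Z)]-\varphi(x)-hL\varphi(x)\big|\le Ch\tau^\beta\|\varphi\|_{(s)},$$

*with $C$ independent of $N$.*

*Proof.* Draw $(z,\rho)$ first. Both conclusions are preserved by averaging over this draw, so we may treat $(z,\rho)$ as deterministic. Then $e^{hL}\varphi(x)=e^{hc}\mathbb E\varphi(x+Z_0)$, where

$$Z_0=hb+\sqrt{2h}\,(\lambda I+S)^{1/2}\xi+(\nu-1_{|z|\le1}\mathbb E\nu)z$$

and $\nu$ is an independent Poisson variable with mean $h\rho/(1\wedge|z|^2)$.

Let $\hat L$ be the probe at scale $\tau/N$. Then

$$\|hw_L\|_{L^2}\le C\sqrt h,\qquad\|(L-\hat L)\varphi\|_\infty\le C\tau^\beta\|\varphi\|_{(s)}.$$

Define $Q=e^{hL}-\sum_{j\ge2}(h\hat L)^j/j!$. Since $L$ and $\hat L$ commute,

$$(Q-I-hL)\varphi=\int_0^h\big(e^{rL}e^{(h-r)\hat L}-I\big)(L-\hat L)\varphi\,dr.$$

The exponentials have norm at most $C$ on bounded functions. So $Q$ satisfies the required error bound.

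To sample $Q$, take $(Z,W)=(Z_0,e^{hc}/(1-h))$ with probability $1-h$. With probability $h2^{1-j}$, for $j\ge2$, draw $j$ independent probes $(Z_i,w_i)$ and take

$$Z=Z_1+\dots+Z_j,\qquad W=-\frac{(2h)^{j-1}}{j!}\,w_1\cdots w_j.$$

Then

$$\mathbb EW^2\le\frac{e^{2hc}}{1-h}+\sum_{j\ge2}\frac{2^{j-1}(Ch)^j}{h\,(j!)^2}\le1+Ch.\qquad∎$$

**Weighted paths.** Suppose that at each $(r,x)$ we can sample a vector $a$ such that $\|a\|_*\le K$ and $a\cdot A$ is elliptic. Let $\bar a(r,x)$ be its mean. Start from $(X_t,M_t)=(x,1)$ and run two independent Poisson clocks.

- At rate $\tau^{-2}$, draw a fresh $a$ and apply Lemma 6 to $L=a\cdot A$ with $N=1$.
- At rate $\Lambda^4\tau^{-2}$, apply Lemma 6 to $L=A_0$ with $N=\Lambda$.

In both cases the coefficients are frozen at the current time and position, and $(X,M)$ is replaced by $(X+Z,MW)$. Between rings the process is constant.

**Lemma 7.** *We have $\mathbb EM_r^2\le C$ for $t\le r\le T$. If $\partial_t\psi+A_0\psi+\bar a\cdot A\psi+\phi=0$ on $[t,t']\times\mathbb R^d$, with $\phi$ bounded, then*

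$$\Big|\psi(t,x)-\mathbb E\Big[M_{t'}\psi(t',X_{t'})+\int_t^{t'}M_r\phi(r,X_r)\,dr\Big]\Big|\le C\tau^\beta\sup_r\|\psi(r,\cdot)\|_{(s)}.$$

*Proof.* Condition on the clocks. A ring of the clock with rate $1/h$ multiplies the second moment by at most $1+Ch$. If $\nu$ is Poisson with mean $T/h$, then $\mathbb E(1+Ch)^\nu=e^{CT}$. This proves the first claim.

By Lemma 6, the generator of $(X,M)$ applied to $M\psi(r,X)$ equals $M(A_0\psi+\bar a\cdot A\psi)(r,X)$, up to an error $C|M|\tau^\beta\|\psi(r,\cdot)\|_{(s)}$. Apply Dynkin's formula for this finite-rate jump process. ∎

## 4. Proof of Theorem 1

An *estimator* on $[t_0,T]$ is a randomized procedure with input $(t,x)\in[t_0,T]\times\mathbb R^d$ that uses fresh randomness at each call. Its *error* is the supremum over inputs of the $L^2$ error. Its *cost* is the supremum of the expected number of steps.

Put $\gamma=\beta/(\beta+1)=1-2/s$. The hypotheses on $s$ and $p$ say that $\alpha\beta>1$ and $p(1-\frac1{\alpha\beta})>2+\frac2\beta$. Choose $\kappa_1$ slightly above $1/(\alpha\beta)$, and then $\kappa_2\in(\kappa_1,1)$ close to $1$, so that

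$$\gamma(\alpha\kappa_1+\kappa_2)>1,\qquad2+2/\beta+p\kappa_1<p.\tag{6}$$

Let $n_0$ be a large constant, fixed in §4.2. In §§4.1–4.3 we assume that an estimator $U_*$ of $u$ on $[t_0,T]$ is given, with error at most $2^{-n_0}$ and cost at most $N_*$, where $N_*\ge\Lambda^4$. We construct estimators $U_n$ on the same interval with error at most $2^{-n}$. Set $U_{-1}=0$, and $U_n=U_*$ for $0\le n\le n_0$.

### 4.1 Estimating $Au$

For the maximum norm, Lemma 5 with $q=\log(16m)$ gives $\mathbb E\|w\|^2\le C\tau^{-2}\log^2(16m)$. Nemirovski's inequality [18] states that independent centered vectors satisfy

$$\mathbb E\Big\|\sum_iY_i\Big\|^2\le C\log(16m)\sum_i\mathbb E\|Y_i\|^2.$$

For the Euclidean norm, $\mathbb E\|w\|^2\le Cm\tau^{-2}$ and variances add. In either case we obtain:

> If $\mathbb E[Y^2\mid Z,w]\le b^2$, then the average of $BN$ independent copies of $wY$ is within $Cb/(\tau\sqrt N)$ of its mean in $L^2$.

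Suppose $U_0,\dots,U_l$ have been constructed. Use the probe at scale $\tau_l=2^{-l/(\beta+1)}$. For each $i=0,\dots,l$, average $B4^{l-i}$ independent copies of

$$w\,\big(U_i(t,x+Z)-U_{i-1}(t,x+Z)\big),$$

and add the averages. The sum has mean $\hat A(\mathbb EU_l)$. By (5) and the bound above, its $L^2$ distance from $Au(t,x)$ is at most

$$C(l+1)2^{-l}/\tau_l+C\tau_l^\beta\le C(l+1)2^{-\gamma l}=:e_l.$$

We upgrade this to $L^4$ with the metric median of [19]. Take five independent copies. Let $V_l$ be the copy that minimizes the radius of a ball centered at it and containing three of the five.

If three copies are within $r$ of $Au$, that radius is at most $2r$, and the ball contains one of those three. Hence $\|V_l-Au\|\le3r$. By Chebyshev's inequality, $\mathbb P(\|V_l-Au\|>3r)\le10(e_l/r)^6$. Therefore

$$\|V_l-Au\|_{L^4}\le C(l+1)2^{-\gamma l}.\tag{7}$$

### 4.2 The Newton step

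For $n>n_0$ set

$$n_1=\lceil\kappa_1n\rceil,\qquad n_2=\lceil\kappa_2n\rceil,\qquad\tau=(n2^n)^{-1/\beta}.$$

We take $n_0$ large enough that $\tau\le\frac12$ and $n_2\le\frac{1+\kappa_2}2n<n$.

Run the weighted path with $a=\nabla F(r,x,V_{n_1}(r,x))$. Write $R_a(y)=F(r,x,y)-a\cdot y$. Equation (3) can be written exactly as

$$\partial_tu+A_0u+\bar a\cdot Au+\mathbb E R_a(Au)=0.\tag{8}$$

By (H2), for $y=Au(r,x)$ and any $y'$,

$$|R_a(y')-R_a(y)|\le K\big(\|V_{n_1}-y\|+\|y'-y\|\big)^\alpha\|y'-y\|.$$

Hölder's inequality and (7) give, at every $(r,x)$,

$$\|R_a(V_l)-R_a(Au)\|_{L^2}\le Cn^22^{-\gamma(\alpha n_1+l)}\qquad(n_1\le l\le n_2).\tag{9}$$

To produce one sample, simulate a path from $(t,x)$ and choose an independent uniform time $r\in[t,T]$. At $(r,X_r)$ draw a fresh $a$ and fresh copies of the required $V_l$. Define

$$\begin{aligned}H_{n_1}&=M_Tg(X_T)+(T-t)M_rR_a(V_{n_1}),\\H_l&=(T-t)M_r\big(R_a(V_l)-R_a(V_{l-1})\big)\qquad(n_1<l\le n_2).\end{aligned}$$

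Let $U_n(t,x)$ be the average of $n4^n$ independent copies of $H_{n_1}$, plus the averages of $4^{n_2-l}$ independent copies of $H_l$ for $n_1<l\le n_2$.

The expectations telescope. By (8), Lemma 7 and (9), the bias is at most

$$C2^{-n}/n+Cn^22^{-\gamma(\alpha n_1+n_2)}.$$

Conditioning on $(r,X_r,M_r)$ gives $\|H_{n_1}\|_{L^2}\le C$, and $\|H_l\|_{L^2}\le Cn^22^{-\gamma(\alpha n_1+l)}$ for $l>n_1$. Since $\gamma<1$, the standard deviation of $U_n$ is at most

$$C2^{-n}/\sqrt n+Cn^32^{-\gamma(\alpha n_1+n_2)}.$$

These constants do not depend on $n_0$. By (6), both bounds are $o(2^{-n})$. Fix $n_0$ so that their sum is at most $2^{-n}$ for all $n>n_0$. This completes the induction.

### 4.3 Cost

Let $N_n=N_*$ for $n\le n_0$, and let $N_n$ be the cost of $U_n$ otherwise. Put $G_n=\max_{i\le n}2^{-pi}N_i\ge N_*$. As $p>2$, the cost of $V_l$ is at most

$$CB\sum_{i\le l}4^{l-i}2^{pi}G_l\le CB2^{pl}G_l.$$

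One path costs at most $C\tau^{-2}(\Lambda^4+B2^{pn_1}G_{n_1})$, and $U_n$ uses at most $Cn4^n$ paths. By (6), there is $c>0$ such that for $n>n_0$,

$$N_n\le CB\big(n4^n\tau^{-2}2^{pn_1}+2^{pn_2}\big)G_{n_2}\le CB\,2^{(p-c)n}G_{n_2}.$$

This has two consequences. First, $G_n$ is constant from some index $n_*\le C\log B$ onward. Second, $G_n\le CB\,G_{n_2}$ for all $n>n_0$.

Starting from $n_*$, at most $C\log\log B$ applications of $n\mapsto n_2$ reach an index at most $n_0$. Thus

$$N_n\le B^{C\log\log B}\,2^{pn}N_*\qquad\text{for all }n.\tag{10}$$

### 4.4 The initial estimator

For $t_0=T$, take $U_*=g$. Suppose $U_*$ is available on $[t_0,T]$, and let $0\le t<t_0$ with $t_0-t\le\delta$. Use the weighted path with $a=0$ and a constant $\tau$. Since $|F(r,x,Au)|\le C$, Lemma 7 gives

$$\big|u(t,x)-\mathbb E[M_{t_0}u(t_0,X_{t_0})]\big|\le C(\delta+\tau^\beta).$$

So the average of $N$ copies of $M_{t_0}U_n(t_0,X_{t_0})$ has error at most $C(\delta+\tau^\beta+2^{-n}+N^{-1/2})$. Choose constants $\delta,\tau,n,N$ that make this at most $2^{-n_0}$.

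This extends $U_*$ backward in time by $\delta$. By (10), it multiplies the cost bound by at most $B^{C\log\log B}$. After $\lceil T/\delta\rceil$ extensions, $U_*$ is defined on $[0,T]$. Now apply (10) with $n=\lceil\log_2(1/\varepsilon)\rceil$. ∎

## 5. Proof of Theorem 2

We first construct a hard problem whose derivatives grow polynomially in $d$. We then rescale it into the unit ball.

### 5.1 A one-dimensional flow

Let $G(r)=\frac12(\sqrt{1+r^2}-1)$. This function is convex and positive off $0$. It satisfies $G(0)=G'(0)=0$ and $|G'|,|G''|\le\frac12$. On $\mathbb T=\mathbb R/2\pi\mathbb Z$ consider

$$w_t=w_{yy}+1_{t>1/2}\,G(w_{yy}),\qquad0\le t\le1.\tag{11}$$

Let $N=2k+2$. We claim that for some $\delta\in(0,1]$ the solution maps $\mathcal S_t$ are defined on $\{w\in C(\mathbb T):\operatorname{osc}w<4\delta\}$ and have the following properties.

- They preserve order and commute with the addition of constants.
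- They are $C^N$ maps into $C(\mathbb T)$, with $\|D\mathcal S_t\|\le1$ and $\|D^q\mathcal S_t\|\le C$ for $2\le q\le N$.

On $[0,\frac12]$ the flow is linear, and at time $\frac12$ it maps $C(\mathbb T)$ boundedly into $C^{5/2}(\mathbb T)$. On $[\frac12,1]$ consider the map

$$w\mapsto\big(w_t-w_{yy}-G(w_{yy}),\ w(\tfrac12)\big).$$

It is smooth from the parabolic Hölder space $C^{5/4,5/2}$ to $C^{1/4,1/2}\times C^{5/2}$. Its derivative at $0$ is the heat operator with initial trace, which is an isomorphism by Schauder theory [20]. The inverse function theorem gives smooth solution maps near $0$, with bounded derivatives up to order $N$.

The maximum principle gives uniqueness, order preservation and the Lipschitz constant $1$. Adding constants extends the maps to all functions of small oscillation. This proves the claim.

By Duhamel's formula,

$$\mu:=\min_\pm\ \mathcal S_1[\pm\delta\sin](0)>0.$$

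Indeed, the linear contribution vanishes at $0$, while the source $G(w_{yy})$ is nonnegative and not identically zero. Put $\theta=\mu/(2\delta)$.

### 5.2 The family

Choose a smooth $\Psi$ with $\Psi=0$ on $(-\infty,0]$, $0\le\Psi'\le1$, and $\Psi'=1$ on $[1,\infty)$. Then $\Psi(r)\ge r-1$. For $\sigma\in\{\pm1\}^d$ let

$$U_\sigma(0,x)=\delta\,\Psi\Big(\sum_j\sigma_j\sin x_j-\theta d\Big).$$

During the time interval $[j-1,j]$, for $j=1,\dots,d$, evolve $U_\sigma$ by (11) in the variable $x_j$:

$$U_\sigma(t,x)=\mathcal S_{t-j+1}\big[U_\sigma(j-1,x+\,\cdot\,e_j)\big](0).$$

Let $m_q(t)$ be the largest supremum norm of a spatial partial derivative of order $q$. Initially $m_1\le\delta$, and $m_q\le C$ for $1\le q\le N$. Since $\|D\mathcal S_t\|\le1$, the bound $m_1\le\delta$ persists. The oscillation in each variable therefore stays at most $\pi\delta<4\delta$, and the evolution is well defined.

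The chain rule gives, for $t\in[j-1,j]$,

$$m_q(t)\le m_q(j-1)+C\sum_{r\ge2}\ \sum_{\substack{q_1+\dots+q_r=q\\q_i\ge1}}\ \prod_im_{q_i}(j-1).$$

By induction on $q$, we get $m_q\le Cd^{q-1}$ throughout $[0,d]$, because each of the $d$ increments is at most $Cd^{q-2}$. Also $|U_\sigma|\le d$. Hence

$$\|U_\sigma(t,\cdot)\|_{(s)}\le C\sum_{l\le k+1}\|\Delta^lU_\sigma(t,\cdot)\|_\infty\le Cd^{3k+2}.\tag{12}$$

Compare $U_\sigma$ with the solution starting from $\delta\sum_j\sigma_j\sin x_j-\delta\theta d-\delta$. That solution remains a sum of functions of one variable. We obtain, for large $d$,

$$U_\sigma(d,0)\ge\mu d-\delta\theta d-\delta\ge1.\tag{13}$$

### 5.3 Rescaling

For $0<\ell\le1$ put

$$\eta=d^{1/\alpha}\ell^{s_*},\qquad u_\sigma(t,x)=\eta\,U_\sigma\big(d(1-t),x/\ell\big).$$

Then $\partial_tu_\sigma+F(t,\partial^2_{j(t)}u_\sigma)=0$, where $j(t)$ is the active coordinate and

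$$F(t,y)=d\ell^2y+\chi(t)\,d\eta\,G(\ell^2y/\eta).$$

Here $\chi$ is the indicator of the nonlinear phases. The equation does not depend on $\sigma$.

We have $0<\partial_yF\le\frac32d\ell^2$. The $\alpha$-Hölder constant of $\partial_yF$ is at most $d\ell^2(\ell^2/\eta)^\alpha=1$. By (12),

$$\|u_\sigma(t,\cdot)\|_{(s)}\le Cd^{3k+2+1/\alpha}\,\ell^{s_*-s}.$$

Since $s<s_*$, taking $\ell$ to be a sufficiently large fixed power of $1/d$ gives (H1)–(H3) with $K=1$. By (13), $u_\sigma(0,0)\ge\eta\ge d^{-C}$.

The family consists of the functions $g_\sigma=u_\sigma(1,\cdot)$ together with $g=0$, whose solution is $0$.

### 5.4 Counting evaluations

Consider an algorithm with root-mean-square error at most $\eta/8$ on the family. Let $Q$ be its expected number of evaluations on $g=0$.

For fixed $x$ and uniformly random $\sigma$, the function $g_\sigma$ vanishes near $x$ unless $\sum_j\sigma_j\sin(x_j/\ell)\ge\theta d$. By Hoeffding's inequality, this event has probability at most $e^{-\theta^2d/2}$.

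Run the algorithm on $0$ and on $g_\sigma$ with the same internal randomness. The run on $0$ is independent of $\sigma$. So the two runs differ with probability at most $Qe^{-\theta^2d/2}$.

By Chebyshev's inequality, the output is below $\eta/2$ with probability at least $15/16$ on $0$, and at most $1/16$ on $g_\sigma$. Hence $Q\ge\frac78e^{\theta^2d/2}$. ∎

## 6. Proof of Theorem 3

In the Euclidean case, the loss in Theorem 1 comes from the variance of $w$, which grows with $m$. To avoid it, we estimate the whole Taylor polynomial of $u$ of degree four. The Hessian can then be read off directly. The full vector $w$ will occur only in scalar products with vectors independent of it.

### 6.1 The equation for Taylor polynomials

Let $\mathcal P$ be the algebra of polynomials on $\mathbb R^d$ modulo terms of degree at least $5$. Give it the Hilbert–Schmidt norm of the symmetric coefficient tensors. Let $\mathcal P^m$ be the corresponding space of $\mathbb R^m$-valued polynomials.

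Products in $\mathcal P$ have dimension-free bounds, and so does the action of a bounded multilinear map on vector-valued polynomials. To see this, bound the image of each tuple of coefficients, sum the squares, and use that symmetrization is a contraction.

Substitute the Taylor polynomial of $\zeta(t,x+\cdot)$ and an element $y\in\mathcal P^m$ into $f$, and expand to degree four. This defines a $C^2$ map $F:\mathcal P^m\to\mathcal P$, in which we suppress $(t,x)$. Its derivatives are $F'(y)\cdot e$ and $F''(y)[e,e']$, where $F'$ and $F''$ are the corresponding expansions of $\nabla_yf$ and $\nabla_y^2f$. These derivatives are $\mathcal P$-linear in $e$ and $e'$. On bounded sets, $F$, $F'$ and $F''$ are bounded uniformly in the dimension.

Let $v(t,x)\in\mathcal P$ be the Taylor polynomial of $u(t,x+\cdot)$. Since $A$ commutes with translations,

$$\partial_tv+F(y)=0,\qquad y:=Av\in\mathcal P^m.$$

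By (2), $\|v(t,\cdot)\|_{(30)}\le C$. We may therefore apply Section 3 to $v$ with $\beta=14$. In particular $|y|\le C$ and $|\partial_tv|\le C$.

Write $y=y^-+y^+$, where $y^-$ contains the terms of degree at most $2$. Products of two terms of degree at least $3$ vanish, so

$$F(y)=F(y^-)+F'(y^-)\cdot y^+.$$

Only the terms of degree at most $1$ in $F'$ matter in the last product, and these are $C^2$ functions of $y^-$. Hence, for $\tilde y$ in a fixed ball,

$$F(y)=F(\tilde y)+F'(\tilde y)\cdot(y-\tilde y)+F''(\tilde y)[y^--\tilde y,\,y^+]+O(|y^--\tilde y|^2).\tag{14}$$

### 6.2 Linearization

Suppose $V$ estimates $v$ on $[t_0,T]$ with error at most $\varepsilon=\tau^8$, where $\tau\le\frac12$. For a $\mathcal P$-valued function $\psi$, define $\tilde A\psi(x)\in\mathcal P^m$ as follows.

- Obtain the components $(1,D,D^2)$ by differentiating the *polynomial* $\psi(x)$.
- Obtain the components $A'$ from the probe at scale $\tau$.
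- Discard the terms of degree above $2$.

There are at most $K$ components in $A'$. Thus $\tilde A\psi(x)=\mathbb E[\omega\psi(x+Z')]$, for a random displacement $Z'$ and a random linear map $\omega$ with $\mathbb E\|\omega\|^2\le C\tau^{-2}$. The map $\omega$ lowers degrees by at most two. By (5), $|\tilde Av-y^-|\le C\tau^{14}$.

Let $\tilde y$ be the average of $\lceil\varepsilon^{-2}\rceil$ copies of $\omega V(t,x+Z')$, projected onto a ball of radius $C$ that contains $y^-$. Independently, draw a single sample $\hat y=w\,V(t,x+Z)^+$. The bounds on $\tilde A$ and (5) give

$$\|\tilde y-y^-\|_{L^2}\le C\tau^7,\qquad|\mathbb E\hat y-y^+|\le C\tau^7.\tag{15}$$

Write $F'(\tilde y)=a+a'$, where $a\in\mathbb R^m$ is the constant term. Then $|a|\le K$ and $a\cdot A$ is elliptic. Define

$$\begin{aligned}\mathcal N\psi&=\mathbb E\big[a'\cdot\hat A\psi+F''(\tilde y)[\tilde A\psi,\hat y]\big],\\\phi&=\mathbb E\big[F(\tilde y)-F'(\tilde y)\cdot\tilde y-F''(\tilde y)[\tilde y,\hat y]\big].\end{aligned}$$

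Take expectations in (14). By (15), replacing $y^+$ by $\mathbb E\hat y$ in the third term costs $O(\tau^{14})$. So does replacing $y^-$ there by $\tilde Av$, and replacing $a'\cdot Av$ by $a'\cdot\hat Av$. Since $\hat y$ and $\tilde y$ are independent,

$$\partial_tv+\bar a\cdot Av+\mathcal Nv+\phi=O(\tau^{14}).\tag{16}$$

On bounded functions, $\mathcal N$ has norm at most $C/\tau$. It also *raises the lowest degree by at least one*. Indeed, $a'$ has no constant term. In the second summand, $\tilde A$ lowers degrees by at most two, while $\hat y$ raises them by at least three.

### 6.3 Solving the linearized equation

Use the weighted path driven by $a$, and put

$$\mathcal G\psi(t,x)=\mathbb E\int_t^TM_r\psi(r,X_r)\,dr,\qquad\Phi=\mathbb E[M_Tv(T,X_T)]+\mathcal G\phi.$$

Apply Lemma 7 to each unit linear functional of (16). This gives $v=\Phi+\mathcal G\mathcal Nv+O(\tau^{14})$. The weights $M_r$ are scalars, so $\mathcal G$ preserves degrees and $(\mathcal G\mathcal N)^5=0$. Therefore

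$$v=\sum_{j=0}^4(\mathcal G\mathcal N)^j\Phi+O(\tau^{10}).\tag{17}$$

We now sample this sum without bias. Suppose $Y$ is an unbiased estimator of $\psi$ with $L^2$ norm at most $b$ at every input.

With $r$ uniform on $[t,T]$, the variable $(T-t)M_rY(r,X_r)$ is unbiased for $\mathcal G\psi$. Its norm is at most $Cb$.

With fresh probes, the variable

$$(a'\cdot w)\,Y(t,x+Z)+F''(\tilde y)\big[\omega Y(t,x+Z'),\hat y\big]\tag{18}$$

is unbiased for $\mathcal N\psi$. To bound it, let $e\in\mathcal P^m$ be independent of $w$. Lemma 5, applied to each coefficient, gives

$$\|e\cdot w\|_{L^2}\le C\tau^{-1}\|e\|_{L^2}.$$

This handles the first term of (18). For the second, write $\hat y=wV^+$ with its own independent probe, and use

$$F''(\tilde y)[e,\hat y]=\big((F''(\tilde y)e)\cdot w\big)V^+.$$

Given all the other factors, $V^+$ has second moment at most $C$. So (18) has norm at most $C\tau^{-2}b$. In the same way, $\phi$ and $\Phi$ have unbiased estimators of norm at most $C/\tau$.

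The sum in (17) thus has an unbiased estimator of norm at most $C\tau^{-9}$. The average of $\lceil\tau^{-38}\rceil$ copies estimates $v$ with error $C\tau^{10}=C\varepsilon^{5/4}$.

Each copy uses at most $C\tau^{-2}$ draws of $\tilde y$ in expectation. Each draw uses at most $C\tau^{-16}$ calls of $V$. The cost is therefore multiplied by at most $C\tau^{-56}=C\varepsilon^{-7}$.

### 6.4 Iteration

Fix a constant $\varepsilon_0$ so small that, for $\varepsilon\le\varepsilon_0$, the new error is at most $\varepsilon^{6/5}$ and the cost factor is at most $\varepsilon^{-8}$. Starting from error $\varepsilon_0$, we reach error $\varepsilon_i=\varepsilon_0^{(6/5)^i}$ with total cost factor at most

$$\prod_{j<i}\varepsilon_j^{-8}\le\varepsilon_i^{-40}.$$

Any accuracy $\varepsilon<\varepsilon_0$ is thus reached with cost factor at most $\varepsilon^{-48}$.

It remains to supply the initial estimator. At time $T$, $v$ is known exactly. Since $|\partial_tv|\le C$, an estimator of $v(t_0,\cdot)$ with error $\varepsilon_0/2$ has error at most $\varepsilon_0$ on $[t_0-\delta,t_0]$, for a constant $\delta>0$. As in §4.4, a constant number of such extensions covers $[0,T]$ at constant cost. ∎

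## 7. Proof of Theorem 4

We use a dimension-free Schauder estimate, in the spirit of [21]. Reverse time and write $Ju=(u,Du,D^2u)$. In this section constants may depend on $n$.

For a bounded function $\psi$ with values in a Euclidean space, define

$$[\psi]=\sup_{x,\ \tau>0}\tau^{-1/4}\big(\operatorname{Var}\psi(x+\sqrt\tau\xi)\big)^{1/2},\qquad\|\psi\|_\circ=\|\psi\|_\infty+[\psi].$$

The formula $\operatorname{Var}Y=\frac12\mathbb E|Y-Y'|^2$, with $Y'$ an independent copy, shows that $[\cdot]$ obeys the usual rules for products and for composition with Lipschitz maps. Also $[P_r\psi]\le[\psi]$. The Gaussian Poincaré inequality gives

$$\big(\operatorname{Var}\psi(x+\sqrt\tau\xi)\big)^{1/2}\le\min\big(\|\psi\|_\infty,\sqrt\tau\,\|D\psi\|_\infty\big).\tag{19}$$

**The linear estimate.** Put $\mathcal W\phi(t)=\int_0^tP_r\phi(t-r)\,dr$ and $\|\phi\|_\mu=\sup_te^{-\mu t}\|\phi(t)\|_\circ$. By (1),

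$$\|D^jP_r\psi\|_\infty\le\sqrt{j!}\,r^{1/4-j/2}[\psi]\qquad(j\ge1).$$

Combine this with (19) and the bound

$$\int_0^\tau\sqrt2\,r^{-3/4}dr+\int_\tau^\infty\sqrt{6\tau}\,r^{-5/4}dr\le16\,\tau^{1/4}.$$

The result is

$$[D^2\mathcal W\phi(t)]\le16\,e^{\mu t}\|\phi\|_\mu.\tag{20}$$

The same estimates give

$$\begin{aligned}\|\mathcal W\phi(t)\|_\circ+\|D\mathcal W\phi(t)\|_\circ+\|D^2\mathcal W\phi(t)\|_\infty&\le C\int_0^tr^{-3/4}\|\phi(t-r)\|_\circ\,dr\\&\le C\mu^{-1/4}e^{\mu t}\|\phi\|_\mu.\end{aligned}\tag{21}$$

Suppose $\sup_t\|a(t)\|_\circ\le C$ and the matrix component of $a$ has norm at most $1/64$. By (20), (21) and the product rule, for a large constant $\mu$,

$$\|a\cdot J\mathcal W\phi\|_\mu\le\big(\tfrac14+C\mu^{-1/4}\big)\|\phi\|_\mu\le\tfrac12\|\phi\|_\mu.\tag{22}$$

This holds for tensor-valued $\phi$ as well.

**Existence.** Set

$$\phi_0=0,\qquad u_i=P_tg+\mathcal W\phi_i,\qquad\phi_{i+1}=f(\zeta,Ju_i).$$

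The composition rule and (20)–(21) give $\|\phi_{i+1}\|_\mu\le C+\frac12\|\phi_i\|_\mu$ for large $\mu$. Hence $\|Ju_i(t)\|_\circ\le C$.

Next, $\phi_{i+1}-\phi_i=a\cdot J\mathcal W(\phi_i-\phi_{i-1})$, where $a$ is the average of $\nabla_yf(\zeta,\cdot)$ along the segment from $Ju_{i-1}$ to $Ju_i$. After increasing $\mu$, (22) shows that $\phi_i$ and $Ju_i$ converge uniformly. The limit $u$ solves the equation.

**Higher derivatives.** Let $\partial=D^j\Delta^l$ have order $N=j+2l\le2n$. We show by induction on $N$ that

$$\sup_{i,t}\|J\partial u_i(t)\|_\circ\le C.$$

The case $N=0$ has been proved. By (2) and (19), $\|J\partial g\|_\circ$ and $\|\partial\zeta\|_\circ$ are bounded. Put $v_i=(\zeta,Ju_i)$. For $N\ge1$ the chain rule gives

$$\partial\phi_{i+1}=\nabla_yf(v_i)\cdot J\partial u_i+\nabla_\zeta f(v_i)\cdot\partial\zeta+R_i.$$

The remainder $R_i$ is a sum of at most $C$ terms of the form $f^{(r)}(v_i)[\partial_1v_i,\dots,\partial_rv_i]$ with $r\ge2$. Each $\partial_q$ is an operator $D^{j'}\Delta^{l'}$ of order between $1$ and $N-1$. Some pairs of spatial indices belonging to *different* factors are contracted. Pairs within one factor are already counted as Laplacians.

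By Cauchy–Schwarz, contracting two tensors over all their shared indices gives a tensor of norm at most the product of their norms. Bound $f^{(r)}$ by $K$, and apply this fact repeatedly to the tensors whose entries are the norms of the entries of $\partial_qv_i$. This shows that each term of $R_i$ is a multilinear expression with a dimension-free bound. The product rule and the induction hypothesis then give $\|R_i(t)\|_\circ\le C$.

Since $\partial u_i=P_t\partial g+\mathcal W\partial\phi_i$, estimate (22) yields

$$\|\partial\phi_{i+1}\|_\mu\le C+\tfrac12\|\partial\phi_i\|_\mu.$$

Induction on $i$ shows that these derivatives exist and are uniformly bounded. Then (20)–(21) complete the induction on $N$.

Passing to the limit in distributions gives $\|\Delta^lu(t,\cdot)\|_\infty\le C$ for $l\le n$. This is the required bound on $\|u(t,\cdot)\|_{(2n)}$.

Finally, the equation has the form (3) with $A_0=0$ and $A=(1,D,D^2,\Delta)$. It is elliptic because $1/64<1/2$. For $n=18$ all the hypotheses of Theorem 3 therefore hold, with a larger $K$ independent of $d$. ∎
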